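\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sv}{\mathsf{v}}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Enc}{Enc}

\begin{document}

\title{Exponential Lower Bounds for Minimax Problems Just Beyond the Nonconvex-Concave and Convex-Nonconcave Settings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
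An $\varepsilon$-stationary point of a smooth minimax problem can be computed with $\mathrm{poly}(1/\varepsilon)$ gradients when the problem is nonconvex-concave or convex-nonconcave. We show that tractability essentially ends with these two classes. We construct smooth problems that are nonconvex-strongly concave or strongly convex-nonconcave on every ball of constant radius, and on which every randomized algorithm needs $2^{\Omega(d)}$ queries to reach a constant accuracy in dimension $d$. These problems are also PPAD-hard. At each point, at most two eigenvalues of $\nabla^2_{xx}f$ or at most one eigenvalue of $\nabla^2_{yy}f$ have the wrong sign, and never both.

As a consequence, we classify all coordinate-free pointwise conditions on the curvature of the two players, with two explicit exceptions. Such a condition admits a polynomial query bound if and only if it forces the problem to be nonconvex-concave or forces it to be convex-nonconcave. There are no exceptions among conditions that do not count multiplicities of eigenvalues.
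\end{abstract}

\section{Introduction}
This paper concerns the complexity of finding a stationary point of
\begin{equation}\label{P}
\min_{x\in\X}\max_{y\in\Y} f(x,y),\tag{P}
\end{equation}
where $\X$ and $\Y$ are compact convex sets and $f$ is smooth. The answer depends on what is assumed about the curvature of $f$.

Convexity on one side is enough for an efficient algorithm. Xu, Zhang, Xu and Lan \cite{XZXL} showed that one single-loop method, alternating gradient projection (AGP), finds an $\varepsilon$-stationary point in $\mathcal O(\varepsilon^{-4})$ iterations for both nonconvex-concave and convex-nonconcave problems. Nested-loop methods attain $\tilde{\mathcal O}(\varepsilon^{-2.5})$ \cite{LJJ,OLR}. Recent work gives matching lower bounds \cite{PZL} and a single-loop method of optimal leading order \cite{ZXS}; see also \cite{WGY}. The doubly smoothed method of Zheng et al.\ \cite{ZZSBL} does not even need to know which side is convex.

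Without any assumption, the problem is intractable. Daskalakis, Skoulakis and Zampetakis \cite{DSZ} proved this for constraints that couple $x$ and $y$. For product constraints, Bernasconi and Castiglioni \cite{BC} proved PPAD-hardness, which was later extended to quadratic objectives \cite{BCCHq}. Bernasconi, Castiglioni, Celli and Hollender \cite{BCCH} proved that $2^{d^{\Omega(1)}}$ queries are needed on $[0,1]^d\times[0,1]^d$ at accuracy $1/\mathrm{poly}(d)$. This is the earlier result closest to ours.

A large territory lies between these two groups of results. The algorithms require the same player to have a convex problem everywhere, while the lower bounds place no restriction on the signs of the curvature. The natural common generalization of the two tractable settings is the \emph{locally one-sided} setting,
\begin{equation}\label{los}
\text{at each point,}\qquad \nabla^2_{xx}f\succeq0\quad\text{or}\quad\nabla^2_{yy}f\preceq0 .
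\end{equation}
Since the unified methods handle either alternative, one may hope that they, or some other method, handle \eqref{los}. One may also hope that a bounded number of eigenvalues of the wrong sign is harmless. More generally, which assumptions on curvature make \eqref{P} tractable?

\medskip
\noindent{\bfseries Contributions}. We show that both hopes fail, even when the two assumptions are combined (Theorem~\ref{thm:main}). Our instances satisfy \eqref{los} with a constant modulus of strong convexity or concavity. Their Hessian blocks $\nabla^2_{xx}f$ and $-\nabla^2_{yy}f$ have at most two and at most one negative eigenvalue, respectively. Yet a constant accuracy requires $2^{\Omega(d)}$ queries, even for randomized algorithms that receive derivatives of all orders. The same construction proves PPAD-hardness.

This yields a converse to the guarantees of \cite{XZXL} (Theorem~\ref{thm:class}). Consider any pointwise condition on $(\nabla^2_{xx}f,\nabla^2_{yy}f)$ that is preserved by linear substitutions in each player's variables and by adding a convex-concave function. There are infinitely many such conditions. Apart from two, which we leave open, each of them either implies one of the two settings of \cite{XZXL} or is exponentially hard. Table~\ref{tab} summarizes the results.

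\begin{table}[ht]
\centering
\caption{Query complexity of finding an $\varepsilon$-stationary point of \eqref{P}. The domains are cubes in \cite{BCCH}, and Euclidean balls and an interval in this paper.}\label{tab}
\smallskip
\begin{tabular}{l|l|l}
\hline
Assumption & Queries & Reference\\ \hline
nonconvex-concave, or convex-nonconcave & $\mathrm{poly}(1/\varepsilon)$ & \cite{XZXL,LJJ,OLR}\\
none & $2^{d^{\Omega(1)}}$ at $\varepsilon=1/\mathrm{poly}(d)$ & \cite{BCCH}\\
\eqref{los}, at most two wrong-sign eigenvalues & $2^{\Omega(d)}$ at constant $\varepsilon$ & {\bfseries Theorem~\ref{thm:main}}\\ \hline
\end{tabular}
\end{table}

The proof rests on the following observation. Suppose that a family $H(\tau,w,y)$ deforms the constant $1$ into the constant $-1$ as $\tau$ runs over $[0,1]$, and that $H(\tau,\cdot,\cdot)$ never has a stationary point with value near zero. Then $e^{-C\tau}H$, with $x=(\tau,w)$ and $C$ large, has no stationary point at all. No such deformation exists, but we build one that fails only at the ends of a hidden path. It lives on a product of two trees, and this bounds the number of wrong-sign eigenvalues. A rapidly oscillating perturbation then separates the points of nonconvexity from the points of nonconcavity.

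Several ingredients come from elsewhere. Hidden paths go back to \cite{HPV}, and their embedding by error-correcting codes to \cite{Rub}. Two nested hard problems are also used in \cite{BC,BCCH}, in a different way. Our elementary steps are the expansions and collapses of \cite{Whi,For}. Cancelling the same objects by two different pairings is the Eilenberg--Mazur swindle \cite{Maz}, and the oscillation is in the spirit of corrugation \cite{Gro}.

Section~\ref{sec:pre} contains the definitions. Section~\ref{sec:disc} constructs the deformation in discrete form, and Section~\ref{sec:smooth} turns it into a smooth function. The complexity results are proved in Section~\ref{sec:comp} and discussed in Section~\ref{sec:conc}.

\medskip
\noindent{\bfseries Notation}. Norms are Euclidean or operator norms, $\B$ is the closed unit ball of $\R^d$, and $\mathcal P_\X$ is the projection onto $\X$. The number of negative eigenvalues of a symmetric matrix $A$ is $\ind A$. All constants, including those in $\mathcal O(\cdot)$, are independent of the dimension and of the instance.

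\section{Stationarity and the End-of-Line Problem}\label{sec:pre}
We call \eqref{P} \emph{normalized} if $\X$ and $\Y$ have diameter at most $3$, $f$ is $C^2$, and $\|\nabla f\|\le 1$ and $\|\nabla^2f\|\le1$ on $\X\times\Y$.

\begin{defi}
A point $(x,y)\in\X\times\Y$ is \emph{$\varepsilon$-stationary} if $\|\nabla G(x,y)\|\le\varepsilon$, where
\[
\nabla G(x,y):=\big(x-\mathcal P_\X(x-\nabla_xf(x,y)),\; y-\mathcal P_\Y(y+\nabla_yf(x,y))\big).
\]
\end{defi}

This is the criterion of \cite{XZXL} with unit stepsizes. The norm of the gradient mapping does not decrease when the stepsizes are shortened, so the guarantees of \cite{XZXL} apply to it. We shall work with
\[
\gap_f(x,y):=\max\Big\{\max_{x'\in\X}\langle\nabla_xf(x,y),x-x'\rangle,\ \max_{y'\in\Y}\langle\nabla_yf(x,y),y'-y\rangle\Big\}.
\]
If $x^+=\mathcal P_\X(x-g)$, then $\langle g,x^+-x'\rangle\le\langle x-x^+,x^+-x'\rangle$ for all $x'\in\X$. Adding $\langle g,x-x^+\rangle$, and arguing likewise for $y$, we obtain for normalized problems
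\begin{equation}\label{gapG}
\gap_f(x,y)\le4\|\nabla G(x,y)\|.
\end{equation}

An instance of \emph{End-of-Line} consists of two maps $\mathrm{succ},\mathrm{pred}:\{0,1\}^n\to\{0,1\}^n$. There is an arc $(u,v)$ if $u\ne v$, $\mathrm{succ}(u)=v$ and $\mathrm{pred}(v)=u$. Let $E$ be the set of arcs and $V$ the set of non-isolated vertices. The vertex $o=0^n$ is a source in $V$. The task is to find an \emph{end}, that is, a sink in $V$ or a source in $V\setminus\{o\}$. This problem is PPAD-complete when the maps are given by circuits \cite{Pap}. When they are given by an oracle, the following bound is standard.

\begin{lem}\label{lem:eol}
A randomized algorithm that finds an end with probability at least $1/2$ on every instance needs $2^{\Omega(n)}$ queries.
\end{lem}
\begin{proof}
Let the graph be one path from $o$ through $N=\lceil2^{n/3}\rceil$ uniformly random distinct vertices, and count the output as one more query. Each of the first $N$ queries extends the known initial segment by at most one vertex, unless it hits an unknown vertex of the path. The latter has probability $\mathcal O(N2^{-n})$. Hence fewer than $N-1$ queries succeed with probability $\mathcal O(N^22^{-n})$.
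\end{proof}

From now on an End-of-Line instance is fixed. Every object built from it has a \emph{name}, consisting of a symbol from a fixed finite list and at most two vertices. An arc is named by its tail. We call a construction \emph{local} if the following can be computed from the relevant names with $\mathcal O(1)$ queries and $\mathrm{poly}(n)$ time: whether a name is in use, the parent of an object in a tree, membership in each set that we define, and the role and new name of an object in each operation.

\section{A Discrete Deformation}\label{sec:disc}

\subsection{Plans and Moves}
\begin{defi}
A \emph{plan} is a finite rooted tree $\Gamma$ together with a finite family of \emph{columns}, repetitions allowed. The vertices of $\Gamma$ are called \emph{rooms} and its edges \emph{walls}. A column is a nonempty connected set of rooms. Its boundary $\partial S$ is the set of walls with exactly one endpoint in $S$. The \emph{wall of} a non-root room is the edge to its parent.
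\end{defi}

We use two moves and their inverses.
\begin{itemize}
\item \emph{Removal.} Choose non-root rooms $r_j$ and distinct columns $S_j$ such that the wall of $r_j$ lies in $\partial S_j$ and in the boundary of no other column. Delete the $S_j$, and merge each $r_j$ into its parent. The inverse move is \emph{insertion}. After an insertion, an old column contains a new room exactly when it contains the parent of that room.
\item \emph{Subtraction.} Choose disjoint groups of columns. Each group consists of a column $S$ and disjoint columns $S_1,S_2,\ldots\subset S$ such that $S_0=S\setminus\bigcup_{j\ge1}S_j$ is nonempty, connected and adjacent to every $S_j$. Replace $S$ by $S_0$. The inverse move is \emph{addition}.
\end{itemize}
These moves preserve the number of rooms minus the number of columns. We also allow two \emph{exceptional} moves.
\begin{itemize}
\item[(E1)] Change the membership in columns of some leaves whose names contain an end.
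\item[(E2)] In a plan with one room, add or delete columns whose names contain an end.
\end{itemize}

\begin{lem}\label{lem:plans}
A local sequence of $\mathcal O(1)$ moves leads from the plan with one room and no column to the plan with one room and one column. All its trees have depth at most three.
\end{lem}

\begin{proof}
Consider a plan whose tree is a star, in which every column is the whole tree and each leaf $\ell$ has been assigned its own column $C$. We first show that all leaves can be deleted together with their columns.

The following moves are made for all pairs $(\ell,C)$ at once, and the new rooms and columns carry $\ell$ as an additional index. Let $B$ denote the current set consisting of $\ell$ and its descendants.
\begin{enumerate}
\item For each $v\in V$, insert a child $p_v$ of $\ell$ with the column $A_v=B\setminus\{p_v\}$. For each arc $e=(u,v)$, insert a room $m_e$ between $\ell$ and $p_u$ with the column $Q_e=\{m_e,p_u\}$. Then insert a child $q_e$ of $m_e$ with the column $M_e=\{m_e\}$. Now $Q_e=\{m_e,p_u,q_e\}$.
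\item Subtract all $Q_e$ from $C$, and then add all $M_e$ to $C$. The leaves $p_v$ that are still in $C$ are those for which $v$ is a sink. Take them out of $C$ by (E1).
\item For each arc $e=(u,v)$, replace $A_v$ by $A_v\setminus Q_e$. Add this column to $Q_e$, which thereby becomes $A_v$. Then add $M_e$ to $A_v\setminus Q_e$, which becomes
\[
T_e=B\setminus\{p_u,q_e,p_v\}.
\]
The groups are disjoint because each vertex is the head of at most one arc.
\item The wall of $m_e$ now lies only in $\partial M_e$. Remove all $m_e$ with the columns $M_e$.
\end{enumerate}
Call the result $\Pi^*$. In $\Pi^*$, the children of $\ell$ are the leaves $p_v$ and $q_e$, and $C$ consists of all rooms except these leaves. The other columns belonging to $\ell$ are the $A_v$ and the $T_e$. This description does not involve the orientation of the arcs.

Now let $\Pi'$ be obtained from the initial star by giving each $\ell$ one child $p_o$, adding the column $A_o=\{\ell\}$, and letting $C$ consist of all rooms except this $p_o$. The unassigned columns remain equal to the whole tree. Apply steps 1--4 to $\Pi'$ with all arcs reversed, except that $p_o$ is already present and already outside $C$. The move (E1) is then needed only for the original sources other than $o$, which are ends. The result is again $\Pi^*$. Running these moves backwards therefore leads from $\Pi^*$ to $\Pi'$. In $\Pi'$, remove each $\ell$ with its column $A_o$, and then each $p_o$ with its column $C$. This completes the deletion.

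Finally, take the star with one leaf $\ell_e$ for each $e\in E$ and one column $C_v$, equal to the whole tree, for each $v\in V$. Assign to $\ell_e$ the column of the tail of $e$. The deletion leaves one room and the columns of the sinks, and (E2) deletes these. Assign instead the column of the head of $e$. Then the columns of the sources remain, and (E2) deletes all but $C_o$. The first sequence reversed, followed by the second, proves the lemma. Every set above is defined by the arcs at the vertices appearing in the names, so the sequence is local.
\end{proof}

\subsection{Patterns on a Product of Two Trees}
Let $\Sigma$ be a second rooted tree, which will belong to the minimizing player. The \emph{cells} of a tree are its vertices and edges. In $\Sigma$ we order each vertex below its incident edges. In $\Gamma$ we order each wall below its incident rooms. Pairs $(a,b)$ of a cell of $\Sigma$ and a cell of $\Gamma$ are called \emph{sites} and carry the product order. Two sites are \emph{neighbors} if they are equal or incident in each coordinate.

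\begin{defi}
A \emph{pattern} is a downward closed set $U$ of sites. We write $U(a)=\{b:(a,b)\in U\}$. An \emph{expansion} passes from a pattern $U$ to a pattern $U'\supseteq U$ such that $U'\setminus U$ is a disjoint union of \emph{dominoes}, and sites of different dominoes are never neighbors. A domino is a set of one of two kinds:
\begin{itemize}
\item an $x$-domino $\{\sv,\se\}\times\{b\}$, where $\sv$ is an endpoint of the edge $\se$ of $\Sigma$;
\item a $y$-domino $\{a\}\times\{r,\omega\}$, where $r$ is an endpoint of the wall $\omega$.
\end{itemize}
The inverse of an expansion is a \emph{collapse}. An \emph{exceptional step} passes between two patterns that differ only at sites with a coordinate whose name contains an end.
\end{defi}

We also need to change the trees. A \emph{refinement} inserts new vertices, each with an edge to its parent, and a new vertex may adopt some children of its parent. The two new cells copy the membership of the parent in the pattern. This again gives a pattern.

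A \emph{stage} is an expansion, a collapse or an exceptional step on a fixed pair of trees. In a \emph{sequence of stages}, the last pattern of each stage and the first pattern of the next are refinements of a common pattern.

\begin{lem}\label{lem:stages}
There is a local sequence of $\mathcal O(1)$ stages such that the pattern is empty throughout the first stage and contains all sites throughout the last.
\end{lem}

\begin{proof}
We represent a plan by the following pattern. The tree $\Sigma$ is a star with root $\sh$, and has an edge $\sd_S$ leading to a leaf $\st_S$ for each column $S$. Let $\bar S$ consist of the rooms of $S$ and all walls incident to them, and set
\[
U(\sh)=\{\text{all walls}\},\qquad U(\sd_S)=\partial S,\qquad U(\st_S)=\bar S .
\]
The first plan of Lemma~\ref{lem:plans} gives the empty pattern. The last one gives the full pattern after adding one $x$-domino. A stage that changes nothing is allowed, so it remains to implement the moves.

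For $\omega\in\partial S$ and $r\in S$, let $\omega(r)$ be the wall incident to $r$ on the path from $r$ to $\omega$. To \emph{fill $S$ toward $\omega$ at $a$} is to add the dominoes $\{a\}\times\{r,\omega(r)\}$, $r\in S$, in order of decreasing distance from $\omega$, with one expansion for each distance. If $\partial S\setminus\{\omega\}\subseteq U(a)$ beforehand, then all other walls incident to $r$ are present when $r$ is added.

\emph{Insertion.} Let $N$ range over the new columns, and let $\omega_N$ be the unique new wall in $\partial N$. Refine $\Gamma$ by the new rooms and $\Sigma$ by the leaves $\st_N$. Then $U(\sh)=U(\sd_N)=U(\st_N)$ is the set of old walls.
\begin{enumerate}
\item Delete $\{\st_N,\sd_N\}\times\{b\}$ for the old walls $b\notin\partial N$.
\item Fill $N$ toward $\omega_N$ at $\st_N$.
\item Add $\{\sh,\sd_N\}\times\{\omega_N\}$.
\end{enumerate}
The result represents the new plan.

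\emph{Subtraction.} In each group, let $\omega_j$ be the wall joining $S_j$ to $S_0$. Since $\Gamma$ is a tree, we have $\partial S_j\setminus\{\omega_j\}\subseteq\partial S$ for $j\ge1$. Refine $\Sigma$ by one vertex $\sk$ per group, with parent edge $\se$, which adopts the leaves of the group.
\begin{enumerate}
\item Delete $\{\sk,\se\}\times\{b\}$ for the walls $b$ that lie in the boundary of no column of the group.
\item For $j\ge1$, add $\{\sk,\sd_{S_j}\}\times\{b\}$, first for the walls $b$ with both endpoints in $S_j$ and then for the rooms $b\in S_j$. Now $\bar S_j\subseteq U(\sk)\cap U(\st_S)$.
\item Fill each $S_j$ toward $\omega_j$ at $\sd_S$.
\item Delete $\{\st_S,\sd_S\}\times\{b\}$ for $b\in\bar S_j\setminus\{\omega_j\}$, first the rooms and then the walls. Now $U(\st_S)=\bar S_0$ and $U(\sd_S)=\partial S_0$.
\item Undo step 2, then step 1, and then the refinement.
\end{enumerate}
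The result again represents the new plan.

In each of these sets, a room belongs to $U(a)$ only together with its incident walls, and $U(a)$ for an edge $a$ is contained in the sets of both its endpoints. So all of them are patterns. In a single $x$-step, the cells $b$ are all rooms or all walls, and dominoes with the same $b$ use cells of $\Sigma$ that are distinct and not incident. In a filling step, the different cells $a$ are not incident, and each wall $\omega(r)$ is incident to no room added at the same $a$ in that step except $r$. Thus different dominoes are never neighbors.

Removal and addition are these sequences reversed. A move (E1) changes only sites whose second coordinate is an affected leaf or its wall. For (E2), we make $U(\st_C)$ empty for the deleted columns $C$ and then undo a refinement, or do the reverse. Both are exceptional steps. Locality is inherited from Lemma~\ref{lem:plans}.
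\end{proof}

The cells of a rooted tree themselves form a rooted tree under incidence, and we use the words parent and descendant in this sense. Assign \emph{level} $2$ to the rooms $\ell$ and the vertices $\sk$, level $4$ to the rooms $m_e$ and the leaves $\st_S$, and level $6$ to the rooms $p_v$ and $q_e$. Each edge has level one less than its child. Levels increase away from the root, and no cell ever changes its level.

\section{Construction of the Hard Instances}\label{sec:smooth}
We take $\X=[0,1]\times\B$, with points $x=(\tau,w)$, and $\Y=\B$.

\subsection{Smoothing the Deformation}
Binary codes of constant rate that correct a constant fraction of errors in polynomial time exist \cite{Jus}. Using one, encode each name $a$ by a unit vector $\Enc(a)\in\{\pm d_0^{-1/2}\}^{d_0}$, where $d_0=\mathcal O(n)$. A vector within distance $\kappa$ of $\Enc(a)$ has at most $\kappa^2d_0$ wrong signs. So for some constant $\kappa\in(0,1)$, the name $a$ can be decoded from any positive multiple of such a vector. In particular, distinct codewords are more than $\kappa$ apart. Define
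\[
\alpha_1=\tfrac14,\qquad R_l=\tfrac{\kappa\alpha_l}{3},\qquad \alpha_{l+1}=\tfrac{R_l^2}{400},\qquad \delta_l=\tfrac{R_l^2}{10},
\]
and write $R_a,\delta_a$ for the values at the level of a cell $a$.

A \emph{placement} of a tree assigns a unit vector $z_a\in\R^d$ to each non-root cell so that
\begin{equation}\label{place}
\begin{aligned}
\|z_a-z_{a'}\|&\le R_a^2/100 &&\text{if $a'$ is a descendant of $a$},\\
\|z_a-z_{a'}\|&\ge3\max\{R_a,R_{a'}\} &&\text{if $a\neq a'$ and neither is a descendant of the other}.
\end{aligned}
\end{equation}
To construct one, let $\zeta_a\in(\R^{d_0})^6$ have $l$th block $\alpha_l\Enc(a')$ if $a'$ is the cell of level $l$ on the path from the root to $a$, and zero if there is no such cell. Put $z_a=(\sqrt{1-\|\zeta_a\|^2},\zeta_a)$. Since $\|\zeta_a\|\le1/2$,
\[
\|\zeta_a-\zeta_{a'}\|\le\|z_a-z_{a'}\|\le2\|\zeta_a-\zeta_{a'}\|.
\]
A descendant of $a$ differs from $a$ only in later blocks, which gives the first line of \eqref{place}. The block at the smaller of the two levels gives the second.

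We place the trees of consecutive stages in orthogonal subspaces, for which any $d\ge12d_0+2$ suffices. If $z_a$ and $z_a'$ are the two placements of the common coarser tree, then
\begin{equation}\label{rot}
\cos\varphi\; z_a+\sin\varphi\; z'_a,\qquad 0\le\varphi\le\pi/2,
\end{equation}
is also a placement, because its squared distances are convex combinations of theirs.

Let $\sigma(s)=1$ for $s\le2$, $\sigma(s)=0$ for $s\ge3$, and $\sigma(s)=\big(1+\exp(\frac1{3-s}-\frac1{s-2})\big)^{-1}$ in between. This function is smooth and satisfies $-\sigma'\ge\sigma(1-\sigma)$. Given a placement, define on $\B$
\[
s_a(w)=\frac{1-\langle w,z_a\rangle}{\delta_a},\qquad \sigma_a=\sigma(s_a),\qquad \rho_a=\sigma_a-\sum_{a'\text{ child of }a}\sigma_{a'},\qquad \xi_a=(1-\delta_a)z_a ,
\]
with $\sigma_a=1$ and $\xi_a=0$ for the root. The \emph{cap} of $a$ is $\{s_a\le5\}$. The \emph{slab} between $a$ and its parent is $\{2\le s_a\le3\}$.

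\begin{lem}\label{lem:caps}
For every placement, the following statements hold on $\B$.
\begin{enumerate}
\item[(i)] The sets $\{1\le s_a\le4\}$ are disjoint. The weights $\rho_a$ are nonnegative and sum to one. On the slab between two cells only their two weights can be nonzero, and off the slabs one weight is locally equal to one.
\item[(ii)] If $w$ lies in the slab between $a_1$ and $a_2$, and the cell $a$ lies on the side of $a_2$ in the tree, then $\langle\nabla\rho_{a_2}(w),\xi_a-w\rangle\ge\rho_{a_1}(w)\rho_{a_2}(w)$.
\item[(iii)] If $\rho_a(w)<1$, then $\|w-\xi_a\|\ge\delta_6$.
\end{enumerate}
\end{lem}
\begin{proof}
On the cap of $a$ we have $\|w-z_a\|^2\le2(1-\langle w,z_a\rangle)\le R_a^2$. By \eqref{place}, the caps of unrelated cells are disjoint. On the cap of a proper descendant of $a$ we have $\|w-z_a\|\le R_a^2/50$, and hence $s_a\le1/5$. This proves (i). It also shows that $s_a(\xi_{a'})\le1$ if $a'$ is $a$ or a descendant of $a$, and $s_a(\xi_{a'})>5$ otherwise. Since $s_a$ is affine, (ii) follows from $-\sigma'\ge\sigma(1-\sigma)$. In (iii), either $s_a(w)>2$, or $s_{a'}(w)<3$ for a child $a'$. In both cases that function differs by at least $1$ from its value at $\xi_a$.
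\end{proof}

We now define
\begin{equation}\label{H}
H(\tau,w,y)=\sum_{(a,b)}g(a,b)\,\rho_a(w)\rho_b(y).
\end{equation}
Divide $[0,1]$ into $\mathcal O(1)$ equal periods: one for each stage, and three between consecutive stages. In each period, parameters vary with $\tau$ by a rescaled copy of $\sigma$, so all their derivatives vanish at the ends of the period. A pattern is represented by $g=-1$ on the pattern and $g=1$ elsewhere.

\begin{itemize}
\item In an expansion from $U$ to $U'$, set $g=-1$ on $U$ and $g=1$ outside $U'$. Let $\lambda$ run from $1$ to $-1$, let $\eta=1/640$, and set
\[
g=\begin{cases}\lambda+\eta(1-\lambda^2)\|w-\xi_{\sv'}\|^2&\text{on an $x$-domino }\{\sv,\se\}\times\{b\},\\
\lambda-\eta(1-\lambda^2)\|y-\xi_{r'}\|^2&\text{on a $y$-domino }\{a\}\times\{r,\omega\}.\end{cases}
\]
Here $\sv'$ is the other endpoint of $\se$, and $r'$ is the other endpoint of $\omega$. A collapse is the same with time reversed.
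\item In an exceptional step, interpolate linearly between the two arrays $g$.
\item Between stages, use the common coarser pattern. The first and third periods are idle, and in the second the placements rotate according to \eqref{rot}.
\end{itemize}
A refinement does not change \eqref{H}, since $\sigma_a$ has coefficient zero when $a$ copies its parent. Hence $H$ is smooth. By Lemma~\ref{lem:caps}(i), its derivatives of order at most three are bounded by a constant. The array $g$ always takes values in $[-1,1]$. It is order-preserving, because patterns are downward closed and sites of different dominoes are incomparable.

Call a point of $\X\times\Y$ \emph{revealing} if $w$ or $y$ lies, at time $\tau$, in the cap of a cell whose name contains an end.

\begin{lem}\label{lem:H}
Let $(\tau,w,y)$ be a non-revealing point with $|H|\le1/10$. Then there is $\xi\in\B$ such that $\langle\nabla_wH,w-\xi\rangle\ge\eta\delta_6^2$ or $\langle\nabla_yH,\xi-y\rangle\ge\eta\delta_6^2$.
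\end{lem}
\begin{proof}
Let $a$ and $b$ be independent random cells with laws $\rho_a(w)$ and $\rho_b(y)$, so that $H=\mathbb Eg$. All sites of positive probability are neighbors, so they meet at most one domino. Since the point is not revealing, $g=\pm1$ at the others.

\emph{Case 1: $\Var g\ge1/10$.} By independence, $\Var g\le\mathbb E\Var_a g+\mathbb E\Var_b g$. Suppose that the first term is at least $1/20$. Then $w$ lies in the slab between a vertex $\sv$ and an edge $\se$, and this term equals $\rho_\sv\rho_\se\mathbb E\Delta^2$, where $\Delta=g(\se,b)-g(\sv,b)\in[0,2]$. Hence $\rho_\sv\rho_\se\mathbb E\Delta\ge1/40$. Differentiate $H$ in the direction $\xi_\sv-w$. By Lemma~\ref{lem:caps}(ii), the weights contribute at most $-1/40$. The dependence of $g$ on $w$ contributes at most $8\eta=1/80$. So $\langle\nabla_wH,w-\xi_\sv\rangle\ge1/80$. If the second term is at least $1/20$, move $y$ from the wall toward the room instead.

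\emph{Case 2: $\Var g<1/10$.} Then $\mathbb Eg^2<0.11$. So a domino has probability greater than $0.89$, and $g^2<1/8$ on it. This implies $|\lambda|\le1/2$.

Suppose that it is an $x$-domino $\{\sv,\se\}\times\{b_0\}$. For any $b$ incident to $b_0$, the sites $(\sv,b)$ and $(\se,b)$ belong to no domino. Both lie in $U$ if $b<b_0$, and both lie outside $U'$ if $b>b_0$. Thus $g(\sv,b)=g(\se,b)$ for every $b$ of positive probability. Move $w$ toward $\xi_{\sv'}$. By Lemma~\ref{lem:caps}(ii), weight can only pass from another edge at $\sv$ to $\sv$, from $\sv$ to $\se$, or from $\se$ to $\sv'$. None of these transfers increases $H$. The quadratic term of $g$ and Lemma~\ref{lem:caps}(iii) therefore give
\[
\langle\nabla_wH,w-\xi_{\sv'}\rangle\ge0.89\cdot2\eta(1-\lambda^2)\|w-\xi_{\sv'}\|^2\ge\eta\delta_6^2 .
\]
For a $y$-domino, the same argument gives $g(a,r)=g(a,\omega)$ for every $a$ of positive probability. Move $y$ toward $\xi_{r'}$. Weight passes from another wall at $r$ to $r$, from $r$ to $\omega$, or from $\omega$ to $r'$. None of these transfers decreases $H$, and the quadratic term gives the same bound.
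\end{proof}

\begin{lem}\label{lem:f0}
There are constants $C,c_0>0$ such that $f_0=e^{-C\tau}H$ satisfies $\gap_{f_0}\ge c_0$ at every non-revealing point.
\end{lem}
\begin{proof}
Choose $C\ge10(1+\sup|\partial_\tau H|)$. If $H\ge1/10$, then $\partial_\tau f_0\le-e^{-C}$. Moreover $\tau$ is not in the last period, where $H\equiv-1$. So moving $\tau$ toward $1$ gives a constant gap. If $H\le-1/10$, move $\tau$ toward $0$. Lemma~\ref{lem:H} covers the remaining case.
\end{proof}

\subsection{Separating Nonconvexity from Nonconcavity}
The function $f_0$ may be nonconvex in $x$ and nonconcave in $y$ at the same point. We remove this overlap with a bounded function that is strictly one-sided everywhere.

\begin{lem}\label{lem:psi}
There is a smooth function $\psi(s,t)$, $2\pi$-periodic in each variable, such that $\max\{\psi_{ss},-\psi_{tt}\}\ge3$ everywhere.
\end{lem}
\begin{proof}
Put $p=s+t$ and $q=s-t$. For small $\gamma>0$, let
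\[
\psi=-\sin p+\gamma(\cos p\sin q-\cos q)-\gamma^2\big(\tfrac12\sin p\cos2q+\tfrac18\sin2p\sin2q\big).
\]
With $D=\psi_{pp}+\psi_{qq}$, we have $\max\{\psi_{ss},-\psi_{tt}\}=2\psi_{pq}+|D|$. Moreover,
\begin{align*}
D&=\sin p+\gamma(\cos q-2\cos p\sin q)+\mathcal O(\gamma^2),\\
\psi_{pq}&=-\gamma\sin p\cos q+\gamma^2\big(\cos p\sin2q-\tfrac12\cos2p\cos2q\big).
\end{align*}
Solving the first equation for $\sin p$ and substituting it in the first term of the second gives
\[
\psi_{pq}=-\gamma D\cos q+\gamma^2\big(\tfrac12+\sin^2p\cos2q\big)+\mathcal O(\gamma^3).
\]
Since $\sin^2p\le|D|+\mathcal O(\gamma)$, we obtain
\[
2\psi_{pq}+|D|\ge(1-2\gamma-2\gamma^2)|D|+\gamma^2-\mathcal O(\gamma^3)\ge\gamma^2/2
\]
for small $\gamma$. Multiply $\psi$ by $6/\gamma^2$.
\end{proof}

\begin{lem}\label{lem:phi}
There is a smooth function $\phi(s,s',t)$ on $\R^3$, with each derivative bounded, such that at every point $\nabla^2_{(s,s')}\phi\succeq I$ or $\phi_{tt}\le-1$.
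\end{lem}
\begin{proof}
Let $M\ge3$ bound $|\psi_{tt}|$. Let $\chi(s,t)\in[0,M]$ be a smooth function of $\psi_{tt}(s,t)$ that equals $0$ where $\psi_{tt}\le-3$ and $M$ where $\psi_{tt}\ge-2$. For small $\gamma>0$, set
\[
\phi=\psi(s,t)+\gamma^2\chi(s,t)\,\psi(s'/\gamma,t/\gamma).
\]
Let a tilde denote evaluation at $(s'/\gamma,t/\gamma)$. Up to errors $\mathcal O(\gamma)$, the block $\nabla^2_{(s,s')}\phi$ equals $\mathrm{diag}(\psi_{ss},\chi\tilde\psi_{ss})$, and $\phi_{tt}$ equals $J:=\psi_{tt}+\chi\tilde\psi_{tt}$. There are three cases.
\begin{itemize}
\item If $\chi\le1/M$, then $\psi_{tt}<-2$, and so $J\le-1$.
\item If $\tilde\psi_{tt}\le-3$, then $J\le-2$, because $\psi_{tt}\le-2$ or $\chi=M$.
\item Otherwise $\psi_{tt}>-3$ and $\tilde\psi_{tt}>-3$. Lemma~\ref{lem:psi} gives $\psi_{ss}\ge3$ and $\chi\tilde\psi_{ss}\ge3/M$.
\end{itemize}
Choose $\gamma$ small and multiply $\phi$ by $M$.
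\end{proof}

\begin{lem}\label{lem:f}
There are a constant $\mu>0$ and a smooth function $f$ on $\X\times\Y$, with derivatives of order at most three bounded by a constant, such that $\gap_f\ge c_0/2$ at every non-revealing point, and at every point:
\begin{enumerate}
\item[(a)] $\nabla^2_{xx}f\succeq\mu I$ or $\nabla^2_{yy}f\preceq-\mu I$;
\item[(b)] at most two eigenvalues of $\nabla^2_{xx}f$ are less than $\mu$, and at most one eigenvalue of $\nabla^2_{yy}f$ is greater than $-\mu$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix a smooth $\vartheta$ supported in $(1,4)$ with $\vartheta'=1$ on $[2,3]$. Define
\[
\theta_1(\tau,w)=\sum_a\beta_a(\tau)\vartheta(s_a(w)),\qquad\theta_2(\tau,y)=\sum_b\beta_b(\tau)\vartheta(s_b(y)),
\]
where the sums run over the non-root cells of $\Sigma$ and $\Gamma$ with their placements at time $\tau$. The coefficients $\beta$ equal one, except that during the idle periods they smoothly switch off, or on, the cells that are absent from the common coarser trees. At those times $H$ does not depend on these cells. By Lemma~\ref{lem:caps}(i), the derivatives of $\theta_1$ and $\theta_2$ of order at most three are bounded by a constant.

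Fix $\tau$ and $y$. Near any $w$, either $H$ is convex in $w$, or $w$ lies in the slab of a cell $a$ with $\beta_a=1$. In the latter case $\nabla_w\theta_1=\nabla s_a$ and $H=\sigma_aH_1+(1-\sigma_a)H_2$, where $H_1$ and $H_2$ are convex with bounded derivatives. Every term of $\nabla^2_{ww}H$ other than the convex part then contains a factor $\nabla_w\theta_1$. The same holds in $y$ with concave functions. Hence, for a constant $C_1$ and all directions $u=(u_0,u_w)$ and $v$,
\[
\nabla^2_{xx}f_0[u,u]\ge-C_1\big(|u_0|+|\langle\nabla_x\theta_1,u\rangle|\big)\|u\|,\qquad
\nabla^2_{yy}f_0[v,v]\le C_1|\langle\nabla_y\theta_2,v\rangle|\,\|v\| .
\]
Let $f_1=f_0+2\mu(\|x\|^2-\|y\|^2)$, where $\mu$ is so small that the gap changes by at most $c_0/4$. Young's inequality gives a constant $C_2$ with
\begin{align}
\nabla^2_{xx}f_1[u,u]&\ge2\mu\|u\|^2-C_2\big(u_0^2+\langle\nabla_x\theta_1,u\rangle^2\big),\label{f1x}\\
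\nabla^2_{yy}f_1[v,v]&\le-2\mu\|v\|^2+C_2\langle\nabla_y\theta_2,v\rangle^2.\label{f1y}
\end{align}
We choose constants $K$, $K_0$ and $\nu$, in this order, and define
\[
f=f_1+\nu^2\phi\big(K_0\tau/\nu,\;K\theta_1/\nu,\;K\theta_2/\nu\big).
\]
The added term has gradient $\mathcal O(\nu)$. Up to $\mathcal O(\nu)\|u\|^2$, its second derivative along $u$ is $\nabla^2\phi[h,h]$, where
\[
h=(h_1,h_2,h_3)=\big(K_0u_0,\;K\langle\nabla_x\theta_1,u\rangle,\;K u_0\,\partial_\tau\theta_2\big).
\]
Up to $\mathcal O(\nu)\|v\|^2$, its second derivative along $v$ is $K^2\phi_{tt}\langle\nabla_y\theta_2,v\rangle^2$.

Take $K^2\ge2C_2$. Where $\phi_{tt}\le-1$, the added term cancels the last term of \eqref{f1y}. Elsewhere $\nabla^2_{(s,s')}\phi\succeq I$. With $M_\phi=\sup\|\nabla^2\phi\|$, we then have
\[
\nabla^2\phi[h,h]\ge\tfrac12(h_1^2+h_2^2)-(2M_\phi^2+M_\phi)h_3^2\ge C_2\big(u_0^2+\langle\nabla_x\theta_1,u\rangle^2\big)
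\]
once $K_0$ is large, and this cancels the last term of \eqref{f1x}. Finally, take $\nu$ so small that the Hessian errors are at most $\mu$ and the gap changes by at most $c_0/4$. This proves (a) and the bound on the gap.

On the subspace $u_0=\langle\nabla_x\theta_1,u\rangle=0$ we have $h=0$, so $\nabla^2_{xx}f[u,u]\ge\mu\|u\|^2$. On the subspace $\langle\nabla_y\theta_2,v\rangle=0$ we have $\nabla^2_{yy}f[v,v]\le-\mu\|v\|^2$. These subspaces have codimension at most two and one, which proves (b).
\end{proof}

\section{Complexity Analysis}\label{sec:comp}

\subsection{Locally One-Sided Setting}
\begin{thm}\label{thm:main}
There are absolute constants $\varepsilon_0,\mu,c>0$ with the following property. Let $\mathcal F_d$ be the class of smooth functions on $([0,1]\times\B)\times\B$ whose derivatives of orders one to three have norm at most $1$, and which satisfy (a) and (b) of Lemma~\ref{lem:f} at every point.
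\begin{enumerate}
\item[(i)] For all large $d$, every randomized algorithm that finds an $\varepsilon_0$-stationary point of each $f\in\mathcal F_d$ with probability at least $1/2$ needs $2^{cd}$ queries. This holds even if a query returns the value and all derivatives of $f$.
\item[(ii)] Finding such a point is PPAD-hard when $f$ and $\nabla f$ are given by a program that evaluates them to $k$ bits in time polynomial in $k$ and the input size.
\end{enumerate}
\end{thm}
\begin{proof}
Divide the function of Lemma~\ref{lem:f} by a constant, and adjust $\mu$, so that it belongs to $\mathcal F_d$. By \eqref{gapG}, there is a constant $\varepsilon_0$ such that every $\varepsilon_0$-stationary point is revealing.

Suppose that $w$ lies at time $\tau$ in the cap of a cell $a$ of level $l$, so that $\|w-z_a\|\le R_l$. By \eqref{rot}, in one of the two subspaces the $l$th block of $z_a$ is $\varrho\alpha_l\Enc(a)$ with $\varrho\ge1/\sqrt2$. Since $R_l\le\kappa\varrho\alpha_l$, decoding that block of $w$ returns the name of $a$. Thus, without any query, we can list at most $12$ names that include all cells whose caps contain $w$. The same applies to $y$.

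For every other non-root cell, the functions $\sigma(s_a)$ and $\vartheta(s_a)$ vanish near the point. By locality, $\mathcal O(1)$ End-of-Line queries therefore determine $f$ in a neighborhood of any given point. At a revealing point, $\mathcal O(1)$ queries find an end among the vertices in the listed names.

An algorithm for $\mathcal F_d$ with $T$ queries thus solves End-of-Line with $\mathcal O(T+1)$ queries. We may take $n=\Omega(d)$, so (i) follows from Lemma~\ref{lem:eol}. Decoding and all local computations take polynomial time. The constants may be taken rational, and the cutoffs $\chi$ and $\vartheta$ may be built from $\sigma$. Then $f$ is locally a composition of a bounded number of fixed smooth functions that, like their derivatives, are computable to $k$ bits in polynomial time. This proves (ii).
\end{proof}

Since the third derivative is bounded, each $f\in\mathcal F_d$ is $(\mu/2)$-strongly convex in $x$ or $(\mu/2)$-strongly concave in $y$ on every ball of radius $\mu/2$. On each small product neighborhood, the problem is therefore of a type that AGP solves in $\mathcal O(\varepsilon^{-2})$ iterations \cite[Theorems 3.1 and 4.1]{XZXL}. The hardness comes entirely from switching between the two types.

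Theorem~\ref{thm:main} also shows that concavity in $y$ cannot be relaxed by even one eigenvalue. If $\nabla^2_{yy}f$ may have a single positive eigenvalue, the nonconvex-concave complexity jumps from polynomial to exponential.

\subsection{General Curvature Conditions}
\begin{defi}
A \emph{curvature condition} is a nonempty set $\mathcal C$ of pairs $(A,B)$ of symmetric matrices, of arbitrary sizes, with two closure properties:
\begin{enumerate}
\item[(i)] if $(A,B)\in\mathcal C$, then $(P^\top AP,Q^\top BQ)\in\mathcal C$ for all rectangular matrices $P,Q$ of compatible sizes;
\item[(ii)] if $(A,B)\in\mathcal C$, $A'\succeq A$ and $B'\succeq B$, then $(A',B')\in\mathcal C$.
\end{enumerate}
A function $f$ \emph{satisfies} $\mathcal C$ if $(\nabla^2_{xx}f,-\nabla^2_{yy}f)\in\mathcal C$ at every point.
\end{defi}

Property (i) says that the condition survives affine substitutions in each player's variables. Property (ii) says that it survives the addition of a convex-concave function. Two particular conditions are
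\[
\mathcal C_+=\{\ind A+\ind B\le1\},\qquad\mathcal C_{\max}=\{\ind A\le1\text{ and }\ind B\le1\}.
\]

\begin{thm}\label{thm:class}
Let $\mathcal C$ be a curvature condition other than $\mathcal C_+$ and $\mathcal C_{\max}$, and consider the normalized problems that satisfy it.
\begin{enumerate}
\item[(i)] If $B\succeq0$ for all $(A,B)\in\mathcal C$, or $A\succeq0$ for all $(A,B)\in\mathcal C$, then an $\varepsilon$-stationary point can be found with $\mathcal O(\varepsilon^{-4})$ gradients in every dimension.
\item[(ii)] Otherwise, finding an $\varepsilon_0$-stationary point is PPAD-hard and needs $2^{\Omega(d)}$ randomized queries in dimension $d$.
\end{enumerate}
\end{thm}
\begin{proof}
In case (i), all the problems are nonconvex-concave or all are convex-nonconcave, and the bound is that of \cite[Theorems 3.2 and 4.2]{XZXL}.

For (ii), suppose that $\ind A'\le\ind A$. Let $P$ map orthonormal negative eigenvectors of $A'$ to suitably scaled orthogonal negative eigenvectors of $A$, and let $P$ vanish on their orthogonal complement. Then $P^\top AP$ is the negative part of $A'$, so $A'\succeq P^\top AP$. Consequently,
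\[
\mathcal C=\{(A,B):(\ind A,\ind B)\in\mathcal D\}
\]
for a downward closed set $\mathcal D$ of pairs of nonnegative integers. Outside case (i), $\mathcal D$ contains $(1,0)$ and $(0,1)$. Since $\mathcal C$ is neither $\mathcal C_+$ nor $\mathcal C_{\max}$, the set $\mathcal D$ also contains $(2,0)$ or $(0,2)$.

Functions in $\mathcal F_d$ have only the index pairs $(0,0)$, $(1,0)$, $(2,0)$ and $(0,1)$. If $(2,0)\in\mathcal D$, they satisfy $\mathcal C$, and Theorem~\ref{thm:main} applies. If $(0,2)\in\mathcal D$, use the functions $(x,y)\mapsto-f(y,x)$, which have the same stationary points up to the exchange of $x$ and $y$.
\end{proof}

The two exceptions count eigenvalues with multiplicity. They disappear if we also require that $(A,B)\in\mathcal C$ imply $(A\oplus A,B\oplus B)\in\mathcal C$. Exactly five conditions then remain. The convex-concave, nonconvex-concave and convex-nonconcave conditions are tractable. The locally one-sided condition and the absence of any condition are exponentially hard.

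\section{Conclusions and Discussion}\label{sec:conc}
We have shown that one-sided convexity makes minimax problems tractable only when the same player has it everywhere. Allowing the convex side to change from place to place raises the complexity from $\mathrm{poly}(1/\varepsilon)$ to $2^{\Omega(d)}$ at constant accuracy, even with at most two eigenvalues of the wrong sign. Up to two exceptional conditions, the two settings unified in \cite{XZXL} are the only maximal tractable curvature conditions.

We have not determined the complexity of $\mathcal C_+$ and $\mathcal C_{\max}$. In our construction, the minimizing player uses one nonconvex direction for time and another for its tree. A hard instance in $\mathcal C_+$ would settle both cases. The classification also does not address assumptions that involve the gradient, the mixed Hessian block or a fixed Euclidean structure, such as the Polyak--{\L}ojasiewicz condition \cite{NSHLR} or interaction dominance \cite{GLWM}. Theorem~\ref{thm:class} indicates that new tractable classes should be sought among assumptions of those kinds.

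\end{document}
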